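\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand\fpr{\hfill$\Box$\null}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\Hph{H_{\rm ph}}
\newcommand\im{{\rm Im}\,}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Time evolution for extended Pauli-Fierz systems\\
(Thermalization and relaxation to the ground states)}
\author{Claude}
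\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study a lattice of interacting finite level atoms, each coupled to its own quantized field. The evolution is the exact Hamiltonian one, and the coupling has any fixed nonzero strength. First, we prove that the system thermalizes, in every dimension and at every positive temperature. For any initial state of the atoms, the spatial averages of local observables are close to their values in an infinite volume KMS state, except during a total time that is bounded independently of the number of atoms (Theorem \ref{T-fin}). On the infinite lattice, translation invariant initial states converge to the set of KMS states (Theorem \ref{T-inf}). They converge to the equilibrium state whenever it is unique, for instance in dimension one or at high temperature (Theorem \ref{T-eq}). This is a Hamiltonian quantum counterpart of Holley's theorem for stochastic Ising models. Second, when the fields start in the vacuum, we prove relaxation to the ground states in the same sense (Theorem \ref{T-zero}). Two hypotheses are used: the form factor vanishes at no positive frequency, and the coupling operators generate all the matter observables under the matter dynamics. No Markov approximation, Fermi Golden Rule, spectral gap or mixing condition is required.
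\end{abstract}

\parindent=0pt
\tableofcontents
\parskip 5pt

\section{Introduction and results.}

Matter coupled to a quantized field is expected to relax to a ground state if the field starts in the vacuum, and to a thermal state if the field is thermal. The usual proofs compare the evolution with a Markov semigroup at small coupling $g$. In this way, Amour and Nourrigat \cite{AN} obtain the relaxation of one atom to its ground state, up to an error $\cO(g)$ in the dipole approximation. Such a comparison needs a coupling that is small relative to the spacing of the Bohr frequencies. For many interacting atoms, this spacing is typically exponentially small in their number. The method therefore gives nothing for a macroscopic body at fixed coupling.

The purpose of this article is to prove relaxation for macroscopic systems directly from the Hamiltonian evolution. The interaction between the atoms is an arbitrary translation invariant one of finite range, and phase transitions are allowed. The initial state may differ from equilibrium at every site, so it is not a local perturbation of an equilibrium state.

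The atoms are fixed and have finitely many levels. Each atom has its own field, as in the usual models of dissipative lattice systems \cite{WVTC}. A field common to all the atoms is not treated.

\subsection{Pauli-Fierz Hamiltonian (on a lattice).}

Fix integers $d,n,r\geq1$ and an inverse temperature $\beta\in(0,\infty]$. Scalar products are antilinear on the left.

{\bf Photons.}

The one photon space is $L^2(\R_+,\C^r)$ and $k>0$ is the frequency. Let $\mathfrak h_1$ be the subspace where $\|f\|_1=\|(1+k^{-1/2})f\|$ is finite. For $f\in\mathfrak h_1$, set $\varphi(f)=a(f)+a^*(f)$ and $W(f)=e^{i\varphi(f)}$, with $[\varphi(f),\varphi(f')]=2i\,\im\langle f,f'\rangle$. These operators act in the GNS space $\mathcal H_{\rm ph}$ of the state
$$\gamma(W(f))=\exp\big(-\tfrac12\langle f,\coth(\beta k/2)f\rangle\big).$$
The $W(f)$ generate a factor $\cF$. The free generator $\Hph$ annihilates the cyclic vector $\Psi_0$ and satisfies $e^{it\Hph}W(f)e^{-it\Hph}=W(e^{ikt}f)$. For $\beta<\infty$ this is the Araki-Woods representation (see \cite{DJ}). For $\beta=\infty$ it is the Fock representation, $\gamma$ is the vacuum, and $\cF$ contains all bounded operators.

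{\bf Matter Hamiltonian.}

Each site $x\in\Z^d$ carries a copy of $\C^n\otimes\mathcal H_{\rm ph}$ and a copy $\cM_x$ of $M_n(\C)\otimes\cF$. For finite $\Lambda\subset\Z^d$, let $\cM_\Lambda$ be the von Neumann tensor product of the $\cM_x$, $x\in\Lambda$. Its elements are the {\it local observables}. Those which do not act on the photons are the {\it matter observables}. Let $\cA$ be the norm closure of the union of the $\cM_\Lambda$. A state or a representation of $\cA$ is {\it locally normal} if it is normal on each $\cM_\Lambda$.

The interaction between atoms is a translation invariant family of self-adjoint matter observables $\Phi(I)\in\cM_I$, with $\Phi(I)=0$ when the diameter of $I$ exceeds a fixed range. One site terms are included. For finite $\Lambda$ and for a matter observable $X$, set
$$V_\Lambda=\sum_{I\subset\Lambda}\Phi(I),\qquad \delta_\Phi(X)=i\sum_I[\Phi(I),X].$$
Let $V_{\partial\Lambda}$ be the sum of the $\Phi(I)$ for which $I$ meets both $\Lambda$ and its complement.

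{\bf Interaction operator.}

Let $Q_1,\dots,Q_r$ be Hermitian $n\times n$ matrices, $(e_j)$ the canonical basis of $\C^r$, and $u$ a function on $\R_+$, the form factor. The coupling constant is included in $u$. With the index $x$ marking the copy at site $x$, set
\be\label{Hx} H_x=H_{{\rm ph},x}+\sum_{j=1}^rQ_{x,j}\,\varphi_x(ue_j),\qquad H_\Lambda=\sum_{x\in\Lambda}H_x+V_\Lambda .\ee
On the cube $\Lambda_L=\{-L,\dots,L\}^d$ we also use periodic boundary conditions. The corresponding operators are written $V^L$ and $H^L$, and $\tau^L_t(A)=e^{itH^L}Ae^{-itH^L}$.

The following two hypotheses hold throughout the article.

{\bf Hypothesis (F).} The function $u$ is continuous and has no zero on $(0,\infty)$, and $\int_0^\infty(k^{-1}+k^2)|u(k)|^2dk<\infty$.

{\bf Hypothesis (G).} A unital $*$-algebra of matter observables which contains all the $Q_{x,j}$ and is stable under $\delta_\Phi$ contains all the matter observables.

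The dipole form factor of \cite{AN}, restricted to finitely many levels, has the form (\ref{Hx}) once the uncoupled photon modes are removed. There, $r=3$ and $u(k)$ is a multiple of $gk^{1/2}\phi(k)$. Then (F) holds for every $g\neq0$ and every Schwartz cut-off $\phi$ without zeros, with no infrared regularization. Ohmic and sub-Ohmic form factors are also allowed.

Hypothesis (G) holds for every $\Phi$ if the $Q_j$ generate $M_n(\C)$. It also holds for the dissipative Ising model, where $n=2$, $r=1$, $Q_1$ is the Pauli matrix $s^z$, and the matter Hamiltonian is
\be\label{Ising} -J\sum_{|x-y|=1}s_x^zs_y^z-b_1\sum_xs^x_x-b_3\sum_xs^z_x,\qquad b_1\neq0 .\ee
Some hypothesis of this kind is needed. For the Heisenberg chain coupled only through $s^z$, the magnetization is conserved and the results below are false.

We write $D(\rho|\sigma)\geq 0$ for the relative entropy (see Appendix A).

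\begin{prop}\label{P-dyn}
i) The operator $H_x$ is essentially self-adjoint. The unitary $\Xi_{x,t}=e^{itH_x}e^{-itH_{{\rm ph},x}}$ belongs to the von Neumann algebra generated by $\cF_x$ and the $Q_{x,j}$. In particular, $\tau^L$ preserves $\cM_{\Lambda_L}$.

ii) For each finite $I$, there is $C_I$ independent of $L$ such that
\be\label{LR}\sum_{y\in\Lambda_L}\sum_j\|[\tau^L_t(A),Q_{y,j}]\|\leq C_I(1+|t|)^d\|A\|,\qquad A\in\cM_I.\ee
As $L\to\infty$, $\tau^L_t(A)$ converges in norm, uniformly for bounded $t$ and for $A$ in the unit ball of $\cM_I$. The limit defines a group $\tau$ of automorphisms of $\cA$ commuting with the translations.

iii) If $\beta<\infty$, the dynamics generated by $H_x$ has a unique normal $\beta$-KMS state $\sigma_x$. Set $\sigma^0_\Lambda=\bigotimes_{x\in\Lambda}\sigma_x$. There is $C$ such that $D(\mu\otimes\gamma^{\otimes\Lambda}|\sigma^0_\Lambda)\leq C|\Lambda|$ for all $\Lambda$ and all states $\mu$ of the atoms in $\Lambda$.
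\end{prop}

These facts are known, and references are given in Appendix B. By Point ii), if $\pi$ is a locally normal representation, then so is $\pi\circ\tau_t$, and $t\mapsto\pi(\tau_t(A))$ is strongly continuous. We often write $A(t)$ for $\tau_t(A)$ or $\tau_t^L(A)$.

\subsection{Statement of results.}

For a state $\rho$ of $\cM_{\Lambda_L}$, we study the spatial averages
\be\label{moy}\bar\rho_t(A)=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\rho\big(\tau^L_t(A_x)\big),\ee
where $A_x$ is the translate of $A$ on the torus.

\begin{defi}\label{D-adm}
Fix any $C_0>0$. A normal state $\rho$ of $\cM_{\Lambda_L}$ is admissible if
$$D(\rho|\sigma^0_{\Lambda_L})\leq C_0|\Lambda_L|\quad(\beta<\infty),\qquad\quad\sum_{x\in\Lambda_L}\rho(H_{{\rm ph},x})\leq C_0|\Lambda_L|\quad(\beta=\infty).$$
A state of $\cA$ is admissible if its restrictions to all the $\cM_{\Lambda_L}$ are.
\end{defi}

For $C_0$ large enough, all the states $\mu\otimes\gamma^{\otimes\Lambda_L}$ are admissible. The state $\mu$ of the atoms is arbitrary: it may be pure, entangled or inhomogeneous.

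\subsubsection{Thermalization.}

\begin{defi}
For $\beta<\infty$, $\cG_\beta$ is the set of translation invariant and locally normal states of $\cA$ which satisfy the $\beta$-KMS condition for $\tau$.
\end{defi}

These are the equilibrium states of the coupled system of atoms and photons. Our main result is the following.

\begin{theo}\label{T-fin}
Let $\beta<\infty$. Let $F$ be a finite set of local observables and let $\varepsilon>0$. There are $N$ and $L_0$ with the following property. For every $L\geq L_0$ and every admissible state $\rho$ of $\cM_{\Lambda_L}$, the inequality
\be\label{main}\inf_{\omega\in\cG_\beta}\ \max_{A\in F}\ |\bar\rho_t(A)-\omega(A)|<\varepsilon\ee
holds for all $t\in\R$ outside a union of $N$ intervals of length one.
\end{theo}

The number $N$ depends neither on $L$ nor on $\rho$. The position of the exceptional intervals does depend on $\rho$, since an admissible state may contain radiation which reaches the atoms very late.

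\begin{theo}\label{T-inf}
Let $\beta<\infty$ and let $\rho$ be a translation invariant admissible state of $\cA$. Then, for every finite set $F$ of local observables,
$$\lim_{t\to\pm\infty}\ \inf_{\omega\in\cG_\beta}\ \max_{A\in F}\ |\rho(\tau_t(A))-\omega(A)|=0.$$
\end{theo}

Both theorems will be proved in Section 4, using Sections 2 and 3.

Let us compare them with earlier work. Return to equilibrium for one finite level system is proved at small coupling in \cite{JP,BFS,DJ,FM}, and at small tunneling in \cite{KMS}. The Markov approximation goes back to Davies \cite{Da}, and versions that are uniform in time are in \cite{Me,AN}. These results are not uniform in the size of the matter system.

For extended systems, a Markovian dynamics is usually postulated. Holley \cite{Ho} proved that translation invariant states of a stochastic Ising model converge to the set of Gibbs states, and Theorem \ref{T-inf} is modelled on his statement. For Lindblad dynamics of many spins see \cite{BCG,CKG}, and see \cite{SA} for a derivation at weak coupling. For Hamiltonian lattice dynamics, the problem of approach to equilibrium is discussed in \cite{JPT}. To our knowledge, it has not been solved before for a general class of infinitely extended interacting quantum systems, even when reservoirs are present.

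\subsubsection{Identification of the limit.}

For a self-adjoint local observable $X$, let $X_\Lambda$ be the sum of its translates supported in $\Lambda$. Set
$$E_\Lambda(X)=-\beta^{-1}\log z(V_\Lambda+X_\Lambda)\quad(\beta<\infty),\qquad E_\Lambda(X)=\inf{\rm spec}(H_\Lambda+X_\Lambda)\quad(\beta=\infty).$$
Here $z(P)$ is the partition function of the perturbation $P$ relative to $\sigma^0_\Lambda$, defined in Appendix A. The quantity $E_\Lambda$ is additive over uncoupled regions, and a bounded perturbation changes it by at most its norm. Hence the limit
$$e(X)=\lim_{L\to\infty}E_{\Lambda_L}(X)/|\Lambda_L|$$
exists. It is the free energy per site, or the ground state energy per site if $\beta=\infty$.

\begin{theo}\label{T-eq}
Let $\beta<\infty$.

i) Every $\omega\in\cG_\beta$ satisfies, for all self-adjoint local $X$,
\be\label{tang} e(X)\leq e(0)+\omega(X).\ee
In particular, $\omega(X)=\frac d{ds}e(sX)|_{s=0}$ whenever this derivative exists.

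ii) Suppose that $d=1$, or that $\beta\max_I\|\Phi(I)\|$ is smaller than a constant depending only on $d$ and on the range. Then $\cG_\beta$ has a single element $\omega_\beta$. Consequently, $\rho(\tau_t(A))\to\omega_\beta(A)$ as $t\to\pm\infty$, for all $A\in\cA$ and all translation invariant admissible $\rho$.
\end{theo}

Theorem \ref{T-eq} follows from standard equilibrium arguments, given in Section 5. It shows that a long chain thermalizes at every positive temperature, from every state of its atoms, in a time independent of its length:
$$\frac1T\int_0^T|\bar\rho_t(A)-\omega_\beta(A)|\,dt\leq\varepsilon+\frac{2N\|A\|}T\qquad(L\geq L_0,\ A\in F).$$

\subsubsection{Relaxation to the ground states.}

Let $\cG_\infty$ be the set of translation invariant states of the atoms which satisfy (\ref{tang}), with $\beta=\infty$, for all self-adjoint matter observables $X$. This is the variational definition of ground states. It does not require an eigenvector in Fock space, and such an eigenvector may fail to exist even for one atom \cite{BHKP}.

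\begin{theo}\label{T-zero}
The conclusions of Theorem \ref{T-fin} and Theorem \ref{T-inf} hold for $\beta=\infty$, when $F$ consists of matter observables.
\end{theo}

Theorem \ref{T-zero} will be proved in Section 6. For one atom at small coupling, see \cite{DK,DGK,AN}.

The theorem excludes permanent metastability. Take the model (\ref{Ising}) with $b_3>0$, and start with all spins down in the photon vacuum. By symmetry, $e(2b_3s_0^z)=e(0)$. Hence every limit point of the magnetization is nonnegative, however small $b_1$, $b_3$ and the coupling are.

Two questions remain open. Our proofs use compactness and give no explicit value of $N$. They also say nothing about an individual site when the initial state is inhomogeneous (compare \cite{HS} for stochastic Ising models).

\subsection{Limit states.}

We reduce the theorems to a statement on states of $\cA$. States of $\cM_{\Lambda_L}$ are extended to $\cA$ in an arbitrary way.

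\begin{defi}\label{D-lim}
A self-adjoint $G\in\cA$ is a test observable if it is the norm limit of self-adjoint $G^L\in\cM_{\Lambda_L}$ with the following property. For each $\varepsilon>0$ there is $N$ such that, for all large $L$ and all admissible $\rho$, the set $\{t:\bar\rho_t(G^L)>\varepsilon\}$ is covered by $N$ unit intervals.

A limit state is a weak$^*$ limit $\omega$ of a net of states $\bar\rho_t$, with $L\to\infty$, $\rho$ admissible and $t$ arbitrary, such that $\omega(G)\leq0$ for all test observables $G$.
\end{defi}

Limit states are translation invariant.

\begin{prop}\label{P-red}
Theorem \ref{T-fin} and Theorem \ref{T-inf} hold for $0<\beta\leq\infty$ if $\cG_\beta$ is replaced by the set of limit states.
\end{prop}

{\it Proof.} Suppose that the first statement fails for some $F$ and $\varepsilon$. Take finitely many test observables and $\varepsilon'>0$. Their exceptional sets are covered by a bounded number of unit intervals. So there are an arbitrarily large $L$, an admissible $\rho$ and a time $t$ for which (\ref{main}) fails while $\bar\rho_t(G^L)\leq\varepsilon'$ for these observables. Let the finite family increase, $\varepsilon'\to0$ and $L\to\infty$. A cluster point of the resulting net is a limit state. This contradicts the failure of (\ref{main}) along the net.

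Let now $\rho$ be a translation invariant admissible state of $\cA$, and form (\ref{moy}) with its restriction to $\cM_{\Lambda_L}$. Most sites are far from the boundary. By Proposition \ref{P-dyn} ii), $\bar\rho_t(A)\to\rho(\tau_t(A))$ for fixed $t$ as $L\to\infty$. Hence there cannot be $N+1$ times, at mutual distances larger than one, where the quantity in Theorem \ref{T-inf} exceeds $2\varepsilon$. The set of such times is therefore bounded. \fpr

It remains to show that limit states are equilibrium states. Suppose that the radiation leaving the atoms violates the KMS condition, tested against some other observable. A layer of two level thermometers then extracts from it a free energy proportional to the volume. This hardly affects the later evolution, because the radiation does not come back. The operation can thus be repeated at each time of violation, and the available free energy bounds the number of such times. The incoming radiation is treated in the same way. Finally, the incoming and outgoing fields generate all the observables, up to central ones. The thermometers serve only in the proof and are not part of the model.

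The use of the free energy per site is due to Holley \cite{Ho}. KMS states are characterized by stability in \cite{HKT}, by thermometers in \cite{KFGV} and by passivity in \cite{PW}. The expression of entropy production through correlations is found in \cite{ELV}. The fields at infinity are built as in \cite{HK}.

\section{Fields at infinity.}

\subsection{Existence.}

Let $\cD$ be the space of all $f$ with $\bar uf\in C_c^\infty((0,\infty),\C^r)$. By (F), it is dense in $\mathfrak h_1$. For $f\in\cD$, define the Schwartz functions
\be\label{kappa}\kappa_j(t)=\langle e^{-ikt}f,ue_j\rangle=\int_0^\infty e^{ikt}\,\overline{f_j(k)}\,u(k)\,dk,\qquad h_j=2\,\im\kappa_j .\ee
The next statement concerns both $\tau^L$ and $\tau$. For $\tau$, the integrals are strong integrals in any locally normal representation.

\begin{prop}\label{P-asy}
Let $f\in\cD$ and $W_x^t(f)=\tau_t(W_x(e^{-ikt}f))$.

i) The norm limits $W^\pm_x(f)$ of $W_x^t(f)$ exist as $t\to\pm\infty$. For $-\infty\leq t,t'\leq\infty$,
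\be\label{dyson} W_x^{t'}(f)=U(t',t)\,W^t_x(f),\ee
where $U$ is the unitary Dyson series solving
$$\partial_{t'}U(t',t)=i\sum_jh_j(t')Q_{x,j}(t')\,U(t',t),\qquad U(t,t)=1.$$

ii) For a fixed sign, the $W_x^\pm(f)$ satisfy the Weyl relations and commute at distinct sites. Moreover $\tau_s(W^\pm_x(f))=W^\pm_x(e^{iks}f)$.

iii) The operators $W_x^\pm(f)$ built from $\tau^L$ converge in norm to those built from $\tau$.
\end{prop}

{\it Proof.} One has $[\varphi(f'),W(f)]=2\,\im\langle f,f'\rangle W(f)$. In finite volume this gives
$$\partial_tW^t_x(f)=i\sum_jh_j(t)Q_{x,j}(t)W^t_x(f).$$
Since the $h_j$ are integrable, Point i) follows, with a convergence that is uniform in $L$. Proposition \ref{P-dyn} ii) then gives Point i) in infinite volume, and Point iii). Point ii) is obtained by letting $t\to\pm\infty$ in the corresponding identities for $W^t_x$. \fpr

For $\zeta\in C_c^\infty(\R)$ and $W=W_x^\pm(f)$, set
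$$\check\zeta(s)=\frac1{2\pi}\int e^{-i\lambda s}\zeta(\lambda)\,d\lambda,\qquad W[\zeta]=\int\check\zeta(s)\,\tau_s(W)\,ds .$$
The finite volume operators $W[\zeta]$ converge in norm to the infinite volume ones. They are entire for the dynamics, with $\tau_t(W[\zeta])=W[e^{i\lambda t}\zeta]$ for $t\in\C$. Their adjoints have the same form.

\subsection{Role of the Lieb-Robinson bound.}

Until the end of Section 3 we work in $\Lambda_L$. Fix a sign, $f$ and $\zeta$, and set $v_y=W^\pm_y(f)[\zeta]$ and
$$\tn M=\sum_{y\in\Lambda_L}\big(\|[v_y,M]\|+\|[v_y^*,M]\|\big).$$
Let $\cA_0$ be the $*$-algebra generated by the matter observables and the $W_x(f')$, $f'\in\mathfrak h_1$.

\begin{lemm}\label{L-com}
Let $M$ be a fixed polynomial in elements of $\cA_0$ and in operators $W_0^\pm(f')[\zeta']$ with the chosen sign. Then $\sup_L\tn M<\infty$, and $\sup_L\tn{M(t)}\to0$ as $t\to\pm\infty$.
\end{lemm}

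{\it Proof.} Take the sign $+$, the other case being symmetric. By the Leibniz rule, it suffices to treat one factor.

If $M=W_0^+(f')[\zeta']$, only $y=0$ contributes. The claim follows from $\|[W^+_0(f_1),W^+_0(f_2)]\|\leq2|\langle f_1,f_2\rangle|$ and the Riemann-Lebesgue lemma.

If $M\in\cA_0\cap\cM_I$, write $W_y^+(f)=U(\infty,t)W^t_y(f)$. By Duhamel's formula and (\ref{LR}),
$$\sum_y\|[W_y^+(f),M(t)]\|\leq\sum_{y\in I}\|[W_y(e^{-ikt}f),M]\|+C\int_t^\infty|h(s)|(1+s-t)^d\,ds .$$
Call the right hand side $m(t)$. It is independent of $L$ and tends to $0$ as $t\to+\infty$. Also, $m(t-s)\leq C(1+|s|)^d$ for $t\geq0$. Since $\sum_y\|[v_y,M(t)]\|\leq\int|\check\zeta(s)|\,m(t-s)\,ds$, and similarly for $v_y^*$, dominated convergence ends the proof. \fpr

\section{Free energy balance.}

In Sections 3 to 5, $\beta<\infty$. Let $\sigma^L$ be the perturbation of $\sigma^0_{\Lambda_L}$ by $V^L$. It is a KMS state for $\tau^L$. By (\ref{pert}), the relative entropies with respect to $\sigma^L$ and to $\sigma^0_{\Lambda_L}$ differ by at most $2\beta\|V^L\|$. By convexity and the invariance of $\sigma^L$, there is $C_1$ such that, for all admissible $\rho$ and all $t$,
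\be\label{budget} D(\bar\rho_t|\sigma^L)\leq C_1|\Lambda_L|,\qquad D(\bar\rho_t|\sigma^0_{\Lambda_L})\leq C_1|\Lambda_L| .\ee

Fix $\nu\in\R$ and $A\in\cA_0$, and let $p_0=(1+e^{-\beta\nu})^{-1}$ and $p_1=1-p_0$. With $v=v_0$ as in Section 2.2, set
$$w=W_0^\pm(f)[(\lambda-\nu)\zeta],\qquad B=A-\tfrac\beta2w .$$
For any operator $M$, set
$$\Gamma(M)=p_0(vM^*+Mv^*)-p_1(M^*v+v^*M),\qquad q(M)=p_0MM^*+p_1M^*M,$$
and define
\be\label{defG} G=\Gamma(A)-\tfrac12q(B).\ee
We shall prove that the infinite volume version of $G$ is a test observable.

\subsection{One layer of thermometers.}

\begin{prop}\label{P-one}
There is $C_2$ independent of $L$ with the following property. For each $\theta\in(0,1]$ and each normal state $\rho$ of $\cM_{\Lambda_L}$, there is a normal state $\hat\rho$ such that
\be\label{near}|\hat\rho(M)-\rho(M)|\leq\theta\,\tn M\qquad(M\in\cM_{\Lambda_L}),\ee
\be\label{gain} D(\hat\rho|\sigma^L)\leq D(\rho|\sigma^L)-\theta^2\sum_{x\in\Lambda_L}\rho(G_x)+C_2\,\theta^3|\Lambda_L| .\ee
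\end{prop}

{\it Proof. First step.} Add at each site a two level system with lowering operator $b_x$ and Hamiltonian $\nu b_x^*b_x$. Put it in its Gibbs state $p$, so that $p(bb^*)=p_0$ and $p(b^*b)=p_1$. Let $\mathbb E_x$ be the partial expectation in this state, and let $\mathbf p=p^{\otimes\Lambda_L}$. Set
$$K_x=v_xb_x+v_x^*b_x^*,\qquad K=\sum_xK_x,\qquad \rho'=(\rho\otimes\mathbf p)(e^{i\theta K}\,\cdot\,e^{-i\theta K}).$$
The $K_x$ commute, by Proposition \ref{P-asy} ii). Let $\hat\rho$ be the restriction of $\rho'$ to $\cM_{\Lambda_L}$. For $M\in\cM_{\Lambda_L}$,
\be\label{conj}\|e^{i\theta K}Me^{-i\theta K}-M\|\leq\theta\,\tn M ,\ee
and the same holds with $K-K_x$ in place of $K$. This proves (\ref{near}).

Define the self-adjoint operator $Y_x(M)=i(M_xb_x-M_x^*b_x^*)$. Since $b_x^2=0$, a direct computation gives
$$\mathbb E_xY_x(M)=0,\qquad\mathbb E_xY_x(M)^2=q(M)_x,\qquad\mathbb E_x\,i[K_x,Y_x(M)]=\Gamma(M)_x .$$
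Consequently, in norm,
\be\label{dev}\mathbb E_x\big(e^{isK_x}Y_x(M)e^{-isK_x}\big)=s\,\Gamma(M)_x+\cO(s^2\|M\|).\ee

{\it Second step.} Let $\delta$ be the generator of the uncoupled dynamics of the system and the thermometers. The state $\sigma^L\otimes\mathbf p$ is KMS for it. Since $\delta(v_x)=i(w_x+\nu v_x)$ and $\delta(b_x)=-i\nu b_x$, one has $\delta(K_x)=Y_x(w)$. This operator commutes with $K_y$ for $y\neq x$. Therefore
$$-i\,e^{i\theta K}\delta(e^{-i\theta K})=-\sum_x\int_0^\theta e^{isK_x}Y_x(w)e^{-isK_x}\,ds .$$
By (\ref{work}) and (\ref{dev}),
\be\label{s2} D(\rho'|\sigma^L\otimes\mathbf p)=D(\rho|\sigma^L)-\frac{\beta\theta^2}2\sum_x\rho(\Gamma(w)_x)+\cO(\theta^3|\Lambda_L|).\ee

{\it Third step.} Let $\rho'_x$ be the restriction of $\rho'$ to the whole system together with the thermometer at $x$. By (\ref{super}),
\be\label{s3} D(\rho'|\sigma^L\otimes\mathbf p)\geq D(\hat\rho|\sigma^L)+\sum_xD(\rho'_x|\hat\rho\otimes p).\ee
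We bound each term of the sum by (\ref{var}), applied to the operator $\theta Y_x(B)$.

The map $\mathbb E_x$ commutes with the conjugation by $e^{i\theta(K-K_x)}$. By Lemma \ref{L-com}, $\tn{\Gamma(B)}$ and $\tn{q(B)}$ are bounded uniformly in $L$. Thus (\ref{dev}) and (\ref{conj}) give
$$\rho'(\theta Y_x(B))=\theta^2\rho(\Gamma(B)_x)+\cO(\theta^3),$$
$$(\hat\rho\otimes p)\big(e^{\theta Y_x(B)}\big)=1+\tfrac12\theta^2\rho(q(B)_x)+\cO(\theta^3).$$
It follows that
$$D(\rho'_x|\hat\rho\otimes p)\geq\theta^2\rho\big(\Gamma(B)_x-\tfrac12q(B)_x\big)-\cO(\theta^3).$$
Insert this in (\ref{s3}) and compare with (\ref{s2}). Since $\Gamma(B)+\frac\beta2\Gamma(w)=\Gamma(A)$, we obtain (\ref{gain}). \fpr

\subsection{Successive layers.}

\begin{prop}\label{P-test}
The operator (\ref{defG}) built from $\tau$ is a test observable.
\end{prop}

{\it Proof.} It is the norm limit of the finite volume operators $G$. Take the sign $+$ and let $\varepsilon>0$. Choose $\theta\in(0,1]$ with $C_2\theta\leq\varepsilon/3$, then an integer $N_0>3C_1/(\varepsilon\theta^2)$. By Lemma \ref{L-com}, there is $T$ such that $N_0\tn{G(t)}\leq\varepsilon/3$ for $t\geq T$. These choices are independent of $L$ and $\rho$.

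Suppose that $\bar\rho_t(G)>\varepsilon$ at times $t_1<\dots<t_{N_0}$ with $t_{m+1}-t_m\geq T$. Define
$$\rho^{(0)}=\bar\rho_0,\qquad\rho^{(m)}=\big(\rho^{(m-1)}\circ\tau^L_{t_m}\big)^{\wedge}\circ\tau^L_{-t_m},$$
where the hat is the operation of Proposition \ref{P-one}. By (\ref{near}), for every $x$,
$$\big|\rho^{(m-1)}(G_x(t_m))-\bar\rho_{t_m}(G)\big|\leq\theta\sum_{l<m}\tn{G(t_m-t_l)}\leq\varepsilon/3 .$$
Since $\sigma^L$ is invariant, (\ref{gain}) yields
$$D(\rho^{(m)}|\sigma^L)\leq D(\rho^{(m-1)}|\sigma^L)-\tfrac13\varepsilon\theta^2|\Lambda_L| .$$
By (\ref{budget}), this gives $D(\rho^{(N_0)}|\sigma^L)<0$, which is impossible. So $\{t:\bar\rho_t(G)>\varepsilon\}$ is covered by $N_0$ intervals of length $2T$.

For the sign $-$, the operations are performed in the order of decreasing times. \fpr

\section{Thermalization.}

In this section, $\omega$ is a limit state.

\subsection{Local normality.}

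\begin{lemm}\label{L-norm}
The state $\omega$ is locally normal.
\end{lemm}

{\it Proof.} Let $I$ be finite. For large $L$, the torus contains at least $c_I|\Lambda_L|$ disjoint translates of $I$, with $c_I>0$. By (\ref{budget}), (\ref{super}) and translation invariance, the restriction of $\bar\rho_t$ to $\cM_I$ has relative entropy at most $C_1/c_I$ with respect to $\sigma^0_I$. Passing to the limit in (\ref{small}), we get
$$\omega(P)\leq s^{-1}\big(C_1/c_I+\log(1+e^s\sigma_I^0(P))\big)$$
for all projections $P\in\cM_I$ and all $s>0$. Hence $\omega(P)\to0$ along any net of projections decreasing to $0$. \fpr

Let $\pi_\omega$ be the GNS representation of $\omega$. We do not know yet that $\omega$ is stationary, so we work in
\be\label{somme}\pi=\bigoplus_{s\in\R}\pi_\omega\circ\tau_s\ee
and omit $\pi$ from the notation. This representation is locally normal. The $\tau_t$ are implemented by shifts, so they extend to automorphisms of $\cN=\pi(\cA)''$. The state $\omega$ is given by the GNS vector $\Omega$ of the summand $s=0$.

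\subsection{The KMS identity for the fields at infinity.}

\begin{prop}\label{P-KMS}
For every $v=W^\pm_x(f)[\zeta]$ and every $A\in\cN$,
\be\label{KMS}\omega(vA)=\omega(A\,\tau_{i\beta}(v)).\ee
\end{prop}

{\it Proof.} By translation invariance and weak density, we may take $x=0$ and $A\in\cA_0$. Write $W=W_0^\pm(f)$ and $\|M\|_\omega^2=\omega(M^*M+MM^*)$.

{\it First step.} The function $\omega(q(\cdot))^{1/2}$ is a seminorm. So the inequality $\omega(G)\leq0$ implies
$$\omega(\Gamma(A))\leq\tfrac12\big(\|A\|+\tfrac\beta2\|w\|_\omega\big)^2 .$$
Replace $A$ by $cA^*$ and optimize over $c\in\C$. For all $\zeta$ and $\nu$, this gives
\be\label{appr}\big|p_0(\nu)\,\omega(W[\zeta]A)-p_1(\nu)\,\omega(AW[\zeta])\big|\leq\tfrac\beta2\,\|A\|\,\big\|W[(\lambda-\nu)\zeta]\big\|_\omega .\ee

{\it Second step.} Take $\vartheta\in C_c^\infty(-1,1)$ with $\sum_{m\in\Z}\vartheta(\cdot-m)=1$. For $0<\eta<1$, let $\vartheta_m(\lambda)=\vartheta(\lambda/\eta-m)$. Apply (\ref{appr}) to $\vartheta_m\zeta$ with $\nu=m\eta$, and sum over $m$. There are $\cO(1/\eta)$ nonzero terms.

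With $\psi(y)=y\vartheta(y)$, the operator on the right hand side is
$$w_m=\eta\int\check\psi(y)\,e^{-imy}\,\tau_{y/\eta}(W[\zeta])\,dy .$$
The vectors $w_m\Omega/(2\pi\eta)$ are the Fourier coefficients of the $2\pi$-periodization of the function $\check\psi(y)\tau_{y/\eta}(W[\zeta])\Omega$. This periodization is bounded uniformly in $\eta$, and the same holds for the adjoints. By Parseval's identity, $\sum_m\|w_m\|_\omega^2=\cO(\eta^2)$. By the Cauchy-Schwarz inequality, $\sum_m\|w_m\|_\omega=\cO(\eta^{1/2})$.

On the left hand side, set $d_j=\sum_mp_j(m\eta)\vartheta_m\zeta-p_j\zeta$ for $j=0,1$. One has $\|d_j\|_{L^2}=\cO(\eta)$ and $\|d_j'\|_{L^2}=\cO(1)$. Thus
$$\|W[d_j]\|\leq\|\check d_j\|_{L^1}\leq C\|d_j\|_{L^2}^{1/2}\|d_j'\|_{L^2}^{1/2}=\cO(\eta^{1/2}).$$
Letting $\eta\to0$, we get $\omega(W[p_0\zeta]A)=\omega(AW[p_1\zeta])$. Finally, replace $\zeta$ by $\zeta/p_0$ and use $p_1(\lambda)/p_0(\lambda)=e^{-\beta\lambda}$. \fpr

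\subsection{The algebra generated by the fields at infinity.}

Let $\cN_0$ be the von Neumann algebra generated by all the $W^+_x(f)$ and $W_x^-(f)$. Let $\cN_1$ be the one generated by all the $W_x^+(f)$ and $Q_{x,j}(t)$. Both are invariant under $\tau$.

\begin{prop}\label{P-gen}
i) One has $\cN_1=\cN$.

ii) For each $Q=Q_{x,j}$ and each $t$, $Q(t)-Q\in\cN_0$.

iii) For each $Q=Q_{x,j}$, there is a self-adjoint $Z$ in the center of $\cN$ with $Q-Z\in\cN_0$. The algebra $\cN$ is generated by $\cN_0$ and these operators $Z$.
\end{prop}

{\it Proof. Point i).} By (\ref{dyson}), $W_x(f)=U(0,\infty)W_x^+(f)\in\cN_1$ for $f\in\cD$. By density of $\cD$ and local normality, $\cN_1$ contains $\cF_x$. It thus contains the $\Xi_{x,t}$ of Proposition \ref{P-dyn}.

Let $X$ be a matter observable belonging to $\cN_1$, and let $\tau^0$ be the dynamics for $\Phi=0$. Then $\tau^0_t(X)$ is the conjugate of $X$ by finitely many $\Xi_{x,t}$, so it belongs to $\cN_1$. Hence $\cN_1$ contains
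\be\label{duh}\frac{\tau_t(X)-\tau^0_t(X)}t=\frac it\int_0^t\sum_I\tau_s\big([\Phi(I),\tau^0_{t-s}(X)]\big)\,ds .\ee
The sum is finite, and the right hand side tends strongly to $\delta_\Phi(X)$ as $t\to0$. By (G), $\cN_1$ contains all the matter observables, and so $\cN_1=\cN$.

{\it Point ii).} Let $f\in\cD$ have only a $j$-th component, and write $h=h_j$. For $c\in\R$, the operator $W_x^+(cf)W_x^-(cf)^*$ belongs to $\cN_0$. Differentiating (\ref{dyson}) at $c=0$, we see that $\int h(s)Q(s)\,ds\in\cN_0$. By (\ref{kappa}), $h$ is an arbitrary real function with Fourier transform in $C_c^\infty(\R\setminus\{0\})$. These functions are dense among the real integrable functions with zero integral. Point ii) follows by strong continuity.

{\it Point iii).} Let $Q'=Q_{y,l}$ and $W=W^+_x(f)$. Since $W^t_x(f)$ commutes with $Q'(t)$,
\be\label{caus} WQ'(t)W^*=U(\infty,t)\,Q'(t)\,U(\infty,t)^* .\ee
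So $WQ'(t)W^*-Q'(t)$ tends to $0$ in norm as $t\to+\infty$. By Point ii), its increments in $t$ belong to $\cN_0$. Therefore
\be\label{incl} WQ'W^*-Q'\in\cN_0 .\ee
The same holds for $W^-_x(f)$, with $t\to-\infty$. It follows that $[Q',\cN_0]\subset\cN_0$.

Replace $f$ by $cf$ in (\ref{incl}) and differentiate at $c=0$. This gives $\int_0^\infty h(s)[Q(s),Q']\,ds\in\cN_0$. We know that $[Q(s)-Q,Q']\in\cN_0$, and we can choose $h$ with $\int_0^\infty h\neq0$. Hence $[Q,Q']\in\cN_0$.

Every derivation of a von Neumann algebra is inner (Kadison-Sakai theorem, \cite{Sa}). Thus $Q=S+Z$, with $S=S^*\in\cN_0$ and $Z$ commuting with $\cN_0$. Likewise $Q'=S'+Z'$. The commutator
$$[Z,Z']=[Z,Q']=[Q,Q']-[S,Q']$$
belongs to $\cN_0$, so it commutes with $Z$. Then $e^{isZ}Z'e^{-isZ}=Z'+is[Z,Z']$, and boundedness in $s$ forces $[Z,Z']=0$. By Points i) and ii), $\cN$ is generated by $\cN_0$ and the operators $Z$. These are therefore central. \fpr

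\subsection{Proofs of Theorem \ref{T-fin} and Theorem \ref{T-inf}.}

By Proposition \ref{P-red} and Lemma \ref{L-norm}, it suffices to show that $\omega$ is a KMS state.

Let $\cK_0$ be the unital $*$-algebra generated by the $W^\pm_x(f)[\zeta]$. It is weakly dense in $\cN_0$ and invariant under $\tau_t$ for $t\in\C$. If $v_1$ and $v_2$ satisfy (\ref{KMS}) for all $A\in\cN$, then so does their product, since
$$\omega(v_1v_2A)=\omega(v_2A\,\tau_{i\beta}(v_1))=\omega(A\,\tau_{i\beta}(v_1v_2)).$$
Hence (\ref{KMS}) holds for all $v\in\cK_0$.

Let $M$ be central in $\cN$ and let $v\in\cK_0$. The entire function $t\mapsto\omega(M\tau_t(v))$ is bounded on horizontal strips. By (\ref{KMS}) it is $i\beta$-periodic, so it is constant. By density,
\be\label{inv}\omega(M\tau_t(A))=\omega(MA),\qquad A\in\cN_0,\ t\in\R .\ee

Let $Z$ be as in Proposition \ref{P-gen} and set $Z_t=\tau_t(Z)-Z$. This operator is self-adjoint and central, and it belongs to $\cN_0$. By (\ref{inv}), for every integer $m\geq 1$,
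$$m\,\omega(Z_t^2)=\sum_{l=0}^{m-1}\omega(Z_t\,\tau_{lt}(Z_t))=\omega\big(Z_t(\tau_{mt}(Z)-Z)\big).$$
The right hand side is bounded, so $\omega(Z_t^2)=0$. By (\ref{inv}) with $M=1$, also $\omega(\tau_s(Z_t^2))=0$ for all $s$. Thus the central operator $Z_t$ annihilates the GNS vector of each summand of (\ref{somme}), and $Z_t=0$.

The operators $Z$ are central and invariant, so they satisfy (\ref{KMS}). Together with $\cK_0$, they generate a weakly dense invariant $*$-subalgebra of $\cN$, made of entire elements satisfying (\ref{KMS}). Hence $\omega$ is invariant and is a $\beta$-KMS state (\cite{BR}, Section 5.3.1). \fpr

\section{Equilibrium states: proof of Theorem \ref{T-eq}.}

We adapt the arguments of \cite{AI,Ar}. Let $\omega$ be a locally normal KMS state, not necessarily translation invariant, and let $\Lambda$ be finite. Denote by $\omega_\Lambda$ its restriction to $\cM_\Lambda$, and by $\sigma_\Lambda$ the perturbation of $\sigma_\Lambda^0$ by $V_\Lambda$.

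In the GNS representation, perturb $\omega$ by $-V_{\partial\Lambda}$. The perturbed dynamics preserves $\cM_\Lambda$ and is generated there by $H_\Lambda$. A factor has at most one normal KMS state, so the perturbed state restricts to $\sigma_\Lambda$. By (\ref{pert}) and monotonicity,
\be\label{gibbs} D(\omega_\Lambda|\sigma_\Lambda)\leq2\beta\|V_{\partial\Lambda}\|,\qquad D(\sigma_\Lambda|\omega_\Lambda)\leq2\beta\|V_{\partial\Lambda}\| .\ee

{\it Point i).} Apply (\ref{pert}) to the perturbations $V_\Lambda+X_\Lambda$ and $V_\Lambda$ of $\sigma^0_\Lambda$, and subtract. Since relative entropy is nonnegative,
$$E_\Lambda(X)-E_\Lambda(0)\leq\omega(X_\Lambda)+\beta^{-1}D(\omega_\Lambda|\sigma_\Lambda).$$
Divide by $|\Lambda|$ and use (\ref{gibbs}) to get (\ref{tang}). The last assertion follows by applying (\ref{tang}) to $sX$ for both signs of $s$.

{\it Point ii).} The set $\cG_\beta$ is not empty, by Theorem \ref{T-fin}.

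Let $d=1$. On intervals, the bounds (\ref{gibbs}) are uniform. Suppose that $\cG_\beta$ has two elements. Then their mean is a KMS state which is not a factor state (\cite{BR}, Theorem 5.3.30). Cutting it by a central projection gives two disjoint locally normal KMS states $\omega'$ and $\omega''$. By Kaplansky's theorem, there are intervals $I_m$ and operators $0\leq A_m\leq1$ in $\cM_{I_m}$ with $\omega'(A_m)\to1$ and $\omega''(A_m)\to0$. By (\ref{small}), the second bound (\ref{gibbs}) for $\omega''$ gives $\sigma_{I_m}(A_m)\to0$. The first bound for $\omega'$ then gives $\omega'(A_m)\to0$, a contradiction.

At high temperature, expand $z(V_\Lambda+sX_\Lambda)$ in its Dyson series (\ref{dys-z}). Since $\sigma^0_\Lambda$ is a product state, the integrands factorize over disjoint supports. So $z$ is the partition function of a polymer gas. The polymers are the connected sets of terms $P$ of $V_\Lambda+sX_\Lambda$, and their weights are bounded by $\prod_P(e^{\beta\|P\|}-1)$. The criterion of \cite{KP} holds if $\beta\max\|\Phi(I)\|$ is small and $s$ lies in a complex disc depending on $X$. There, $|\Lambda|^{-1}\log z$ is holomorphic and bounded uniformly in $\Lambda$. By Vitali's theorem, $e(sX)$ is differentiable at $s=0$. Point i) then determines $\omega(X)$ for every self-adjoint local $X$.

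In both cases, the convergence follows from Theorem \ref{T-inf}. \fpr

\section{Relaxation to the ground states.}

We now take $\beta=\infty$ and prove Theorem \ref{T-zero}. The identity (\ref{KMS}) was stable under products, but the property of annihilating a vector is not. Causality will replace this step.

Set $R_\Lambda=(1+\sum_{x\in\Lambda}H_{{\rm ph},x})^{-1/2}$. For $x\in\Lambda$, we use the standard bounds
\be\label{std}\|\varphi_x(f)R_\Lambda\|\leq C\|f\|_1,\qquad\|(W_x(f)-W_x(f'))R_\Lambda\|\leq C(1+\|f\|_1)\|f-f'\|_1 .\ee
They give $\frac12H_{{\rm ph},x}-C\leq H_x\leq2H_{{\rm ph},x}+C$. By conservation of energy, $\bar\rho_t(H_{{\rm ph},x})\leq C$ for all admissible $\rho$ and all $t$. Hence every limit state $\omega$ satisfies
\be\label{ener}|\omega(A)|\leq C_\Lambda\|R_\Lambda AR_\Lambda\|,\qquad A\in\cM_\Lambda .\ee

\subsection{Limit states are vacua for the fields at infinity.}

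\begin{prop}\label{P-vac}
Every limit state satisfies $\omega(W^\pm_x(f))=e^{-\|f\|^2/2}$ for all $f\in\cD$.
\end{prop}

{\it Proof.} Let $\rho'$ be a normal state of one field, with finite energy. The function $\chi(c)=\rho'(W(cf))$ satisfies
$$\chi'(c)+c\|f\|^2\chi(c)=i\rho'\big(a^*(f)W(cf)+W(cf)a(f)\big).$$
So $|\chi(1)-e^{-\|f\|^2/2}|^2\leq4\rho'(a^*(f)a(f))$. By Plancherel's theorem,
$$\int\big|\rho'(W(e^{ikt}f))-e^{-\|f\|^2/2}\big|^2dt\leq8\pi\,\sup_k\frac{|f(k)|^2}k\ \rho'(\Hph).$$
Apply this to $\bar\rho_s$ and $e^{-iks}f$, and let $s\to\pm\infty$. By Fatou's lemma, the function $t\mapsto\bar\rho_t(W_0^\pm(f))-e^{-\|f\|^2/2}$ is bounded in $L^2(\R)$, uniformly in $L$ and $\rho$. By (\ref{std}), it is also uniformly Lipschitz. So its modulus exceeds $\varepsilon$ only in a bounded number of unit intervals. Thus the real and imaginary parts of $W_0^\pm(f)-e^{-\|f\|^2/2}$, and their opposites, are test observables. \fpr

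\subsection{Representation and discretization.}

Fix a limit state $\omega$. It need not be locally normal, so we use a smaller algebra.

Call $A\in\cM_\Lambda$ {\it regular} if $R_\Lambda^{-1}AR_\Lambda$ and $R_\Lambda^{-1}A^*R_\Lambda$ are bounded. The matter observables, the $W_x(f)$ with $f$ compactly supported in $(0,\infty)$, and the unitary groups of the finite volume Hamiltonians are regular. The norm closure $\cA_{\rm reg}$ of the algebra of regular operators is therefore invariant under $\tau$.

In the GNS space of $\omega$, consider the vectors $\Psi$ such that $\pi_\omega(1(H_{{\rm ph},x}>\lambda))\Psi\to0$ as $\lambda\to\infty$, for every $x$. They form a closed subspace, which is invariant under $\cA_{\rm reg}$ and contains the GNS vector by (\ref{ener}). We restrict $\pi_\omega$ to $\cA_{\rm reg}$ and to this subspace, and then define $\pi$, $\Omega$ and $\cN_1$ as in Section 4. For a norm bounded net of regular operators in $\cM_\Lambda$, one has
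\be\label{cont}\|(A_m-A)R_\Lambda\|\to0\quad\Longrightarrow\quad\pi(A_m)\to\pi(A)\ \hbox{ strongly}.\ee
This is clear for the summand $s=0$, and it extends to the others by Proposition \ref{P-dyn} ii). In finite volume, the integrands in (\ref{dyson}) and (\ref{duh}) are continuous for the norm $\|\cdot R_{\Lambda_L}\|$. So these identities remain true in $\pi$, and $t\mapsto A(t)$ is strongly continuous for $A\in\cA_{\rm reg}$.

We also use the discretization of \cite{GJ}. For small $\eta>0$, cut $\R_+$ at the points $(1+\eta)^m$, $m\in\Z$. On each interval, let $k_\eta$ be its left endpoint. Select finitely many intervals, so that the restriction $u_\eta$ of $u$ to their union satisfies $\|u-u_\eta\|_1\leq\eta$. Let $\mathfrak h^\eta$ be the finite dimensional space spanned by the restrictions of the $ue_j$ to the selected intervals. Replacing $(k,u)$ by $(k_\eta,u_\eta)$ defines $H^\eta_\Lambda$ and $\Xi^\eta_{x,t}$. The difference $\Delta=H_\Lambda-H_\Lambda^\eta$ satisfies
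\be\label{disc}\|\Delta R_\Lambda^2\|+\|R_\Lambda\Delta R_\Lambda\|\leq C_\Lambda\eta .\ee
Moreover $H^\eta_\Lambda=H'\otimes1+1\otimes H''$. Here $H'$ acts on the atoms of $\Lambda$ and their modes in $\mathfrak h^\eta$, and has compact resolvent. The operator $H''\geq0$ is the free Hamiltonian of the other modes.

\begin{lemm}\label{L-gen0}
The algebra $\cN_1$ contains the matter observables. It also contains the regular operators acting only on the atoms of $\Lambda$ and their modes in $\mathfrak h^\eta$.
\end{lemm}

{\it Proof.} As before, $W_x(f)\in\cN_1$ for $f\in\cD$. By (\ref{std}) and (\ref{cont}), the same holds for $f\in\mathfrak h^\eta$. A bounded operator on these finitely many modes is the strong limit of a bounded net of combinations of Weyl operators. The free Hamiltonian of these modes has compact resolvent, so the convergence also holds in the sense of (\ref{cont}).

In particular $\Xi^\eta_{x,t}\in\cN_1$. By (\ref{disc}) and Duhamel's formula, $\Xi^\eta_{x,t}\to\Xi_{x,t}$ in the sense of (\ref{cont}) as $\eta\to0$. So $\Xi_{x,t}\in\cN_1$. Now (\ref{duh}) and (G) give the first assertion, and the second follows. \fpr

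\subsection{Positivity of the energy.}

The spectrum of a bounded continuous vector function of $t$ is the support of its Fourier transform, with the convention that $e^{i\nu t}$ has spectrum $\{\nu\}$. The spectrum lies in $[0,\infty)$ exactly when the function has a bounded holomorphic extension to the upper half-plane. This gives the following rule.

\hskip1cm{\bf (S)} If $\xi$ and $\xi'$ have their spectra in $(-\infty,c]$ and $[0,\infty)$, then $\langle\xi(t),\xi'(t)\rangle$ has its spectrum in $[-c,\infty)$.

We say that an operator $A$ is {\it raising} if $t\mapsto A(t)\Omega$ has its spectrum in $[0,\infty)$.

\begin{prop}\label{P-pos}
The state $\omega$ is invariant on $\cN_1$, and every element of $\cN_1$ is raising.
\end{prop}

{\it Proof.} By (\ref{std}) and (\ref{dyson}), the groups $c\mapsto W_x^\pm(cf)$ are strongly continuous. Let $a_x^\pm(f)$ be the corresponding annihilation operators. They annihilate $\Omega$, by Proposition \ref{P-vac}.

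Let $f\in\cD$ have only a $j$-th component, and write $Q=Q_{x,j}$, $\kappa=\kappa_j$ and $a^\pm=a^\pm_x(f)$. Differentiating (\ref{dyson}) and (\ref{caus}) with respect to $f$ gives
\be\label{aQ} a^+-a^-=-i\int\kappa(s)Q(s)\,ds,\qquad[a^\pm,Q'(t)]=-i\int_t^{\pm\infty}\kappa(s)[Q(s),Q'(t)]\,ds\ee
for $Q'=Q_{y,l}$. It also shows that $Q'(t)$ preserves the domains of the field operators. Here $\kappa(s)=\int e^{iks}\chi(k)\,dk$, where $\chi=\bar f_ju$ is an arbitrary element of $C_c^\infty(0,\infty)$.

A {\it word} is a product $B=Q^{(1)}(t_1)\cdots Q^{(m)}(t_m)$, where each $Q^{(i)}$ is one of the $Q_{y,l}$.

{\it First step: words are raising.} The empty word is raising. Assume that $B$ is raising. Fix a word $B'$, a number $c>0$ and $\zeta\in C_c^\infty(-\infty,-c)$, and set
$$\ell(A)=\int\check\zeta(t)\,\langle B'\Omega,A(t)\Omega\rangle\,dt .$$
The vectors $Q(s+t)B(t)\Omega$ lie in the span of the vectors $B'\Omega$. To prove that $Q(s)B$ is raising, it is therefore enough to show that $\ell(Q(s)B)=0$.

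Let $\chi$ be supported in $(0,c)$. Commuting the creation operator with $B'$ by (\ref{aQ}), we see that $t\mapsto a_x^\pm(e^{ikt}f)^*B'\Omega$ is bounded and has its spectrum in $(0,c)$. By (S), $\ell(a^\pm B)=0$. Clearly $\ell(Ba^\pm)=0$ too. Hence, by (\ref{aQ}), $\int\kappa(s)y^\pm(s)\,ds=0$, where
$$y^\pm(s)=\sum_{i:\ \pm(s-t_i)>0}\ell\Big(Q^{(1)}(t_1)\cdots[Q(s),Q^{(i)}(t_i)]\cdots Q^{(m)}(t_m)\Big).$$
Each $y^\pm$ is bounded and supported in a half-line. Its Fourier transform is thus the boundary value of a function holomorphic in a half-plane. It vanishes on an interval, so $y^\pm=0$ almost everywhere (\cite{Hor}, Section 3.1). Adding the two functions and using continuity, we obtain
$$y(s):=\ell(Q(s)B)=\ell(BQ(s))\qquad(s\in\R).$$
The second expression and the first identity (\ref{aQ}) give $\int\kappa y=0$ for all $\chi\in C_c^\infty(0,\infty)$.

Now define $\kappa$ by the same formula for any $\chi\in C_c^\infty(-\infty,c)$. The function $t\mapsto\int\overline{\kappa(s)}\,Q(s+t)B'\Omega\,ds$ has its spectrum in $(-\infty,c)$. So the first expression and (S) give $\int\kappa y=0$ again. The two half-lines cover $\R$, hence $y=0$.

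{\it Second step.} Let $W$ be a finite product of operators $W^+_x(f_x)$ at distinct sites, and let $a=\sum_xa_x^+(f_x)$. We show by induction on $m$ that $B(a^*)^m$ is raising for every word $B$. Write
$$B(a^*)^m=a^*B(a^*)^{m-1}-[a^*,B](a^*)^{m-1}.$$
By (\ref{aQ}), $[a^*,B]$ is an integral of words, so the last term is raising. For the first term, test against vectors $\Psi=B'P\Omega$, where $B'$ is a word and $P$ is a polynomial in the outgoing creation operators. By (\ref{aQ}) and the canonical commutation relations, $t\mapsto a(t)\Psi$ is bounded and has its spectrum in $(-\infty,0]$. So (S) applies and the induction is complete.

The series $W\Omega=\omega(W)\sum_m(ia^*)^m\Omega/m!$ converges uniformly under time translations. Hence $BW$ is raising.

{\it Third step.} Let $\mathcal Q$ be the norm closed span of the integrals of words against finite measures in the time variables. It is a $C^*$-algebra, and $W\mathcal QW^*\subset\mathcal Q$ by (\ref{caus}). The products $MW$ with $M\in\mathcal Q$ therefore span a weakly dense $*$-subalgebra of $\cN_1$. All its elements are raising.

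For $A$ in this subalgebra, $\omega(A(t))$ and its complex conjugate both have their spectra in $[0,\infty)$. So $\omega(A(t))$ is constant, and $\omega$ is invariant on $\cN_1$. Then $\|A(t)\Omega\|=\|A\Omega\|$ for $A\in\cN_1$, and the raising property extends to $\cN_1$ by density. \fpr

\subsection{Proof of Theorem \ref{T-zero}.}

By Proposition \ref{P-red}, it suffices to prove (\ref{tang}) for $\omega$. Fix a cube $\Lambda$ and a small $\eta$, and write $R=R_\Lambda$. Let $(\psi_i)_{i\geq0}$ be an orthonormal basis of eigenvectors of $H'$, with eigenvalues $\lambda_0\leq\lambda_1\leq\cdots$. The operators
$$A_i=|\psi_0\rangle\langle\psi_i|\otimes1$$
are regular. They belong to $\cN_1$ by Lemma \ref{L-gen0}, and $[H_\Lambda^\eta,A_i]=-(\lambda_i-\lambda_0)A_i$.

{\it First step.} We differentiate $\phi_i(t)=\omega(A_i^*\tau_t(A_i))$ at $t=0$. Split the one photon operator $k-k_\eta$ into blocks with respect to $\mathfrak h^\eta$ and its orthogonal complement. The second quantization of the block on the complement commutes with $A_i$. All the other terms of $\Delta$ have degree at most one in the modes of the complement, and degree at most two in those of $\mathfrak h^\eta$. The $\psi_i$ lie in the domain of the number operator. Hence $[H_\Lambda,A_i]R$ and $R[H_\Lambda,A_i]$ are bounded.

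Since $\|(e^{itH_\Lambda}-1)R\|\to0$, it follows that
$$t^{-1}A_i^*\big(e^{itH_\Lambda}A_ie^{-itH_\Lambda}-A_i\big)\to iA_i^*[H_\Lambda,A_i]$$
for the norm $\|R\cdot R\|$. By (\ref{ener}), $\omega$ extends continuously to such limits. The boundary interaction is treated by Duhamel's formula, as in (\ref{duh}). This gives
$$\phi_i'(0)=i\,\omega\big(A_i^*[H_\Lambda+V_{\partial\Lambda},A_i]\big).$$
By Proposition \ref{P-pos}, $\phi_i(t)=\int e^{i\lambda t}dm(\lambda)$ for a positive measure $m$ on $[0,\infty)$. So
$$\int_0^t\im\phi_i(s)\,ds=\int\frac{1-\cos\lambda t}\lambda\,dm(\lambda)\geq0 ,$$
and $\im\phi_i'(0)\geq0$. Summing over $i\leq i_0$, we get
\be\label{cool}\sum_{i\leq i_0}(\lambda_i-\lambda_0)\,\omega(A_i^*A_i)\leq\Big|\omega\Big(\sum_{i\leq i_0}A_i^*[\Delta+V_{\partial\Lambda},A_i]\Big)\Big| .\ee

{\it Second step.} The operator $P=\sum_{i\leq i_0}A_i^*A_i$ is a projection. So $V_{\partial\Lambda}$ contributes at most $2\|V_{\partial\Lambda}\|$ to (\ref{cool}).

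For a suitable constant, the form $M=H_\Lambda^\eta+C_\Lambda$ is equivalent to $R^{-2}$, uniformly for small $\eta$. One has $\sum_iA_i^*MA_i\leq M$, and $P$ commutes with $M$. Thus, by (\ref{disc}),
$$\Big\|R\Big(\sum_{i\leq i_0}A_i^*\Delta A_i-P\Delta\Big)R\Big\|\leq C_\Lambda\eta .$$
By (\ref{ener}), $\Delta$ contributes at most $C_\Lambda\eta$ to (\ref{cool}), uniformly in $i_0$.

Again by (\ref{ener}), $\omega(P)\to1$ as $i_0\to\infty$. So the restriction of $\omega$ to the operators on the space of $H'$ is given by a density matrix $\varrho$, and
$${\rm tr}(\varrho H')\leq\lambda_0+2\|V_{\partial\Lambda}\|+C_\Lambda\eta .$$
Take $\varrho$, with the other modes in the vacuum, as a trial state. Since $\lambda_0=\inf{\rm spec}(H_\Lambda^\eta)$, we obtain for every self-adjoint matter observable $X$,
$$\inf{\rm spec}(H^\eta_\Lambda+X_\Lambda)\leq\inf{\rm spec}(H^\eta_\Lambda)+\omega(X_\Lambda)+2\|V_{\partial\Lambda}\|+C_\Lambda\eta .$$
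Let $\eta\to0$, using (\ref{disc}). Then divide by $|\Lambda|$ and let the cube increase to $\Z^d$. This gives (\ref{tang}). \fpr

\appendix

\section{Standard entropy identities.}

For normal states of a von Neumann algebra, $D(\rho|\sigma)\in[0,\infty]$ is Araki's relative entropy. For density matrices, it equals ${\rm tr}\,\rho(\log\rho-\log\sigma)$. The following facts are in \cite{OP}, Chapters 5 and 12. See also \cite{DJP} and \cite{BR}, Section 5.4.1.

The function $D$ is convex, lower semicontinuous, invariant under automorphisms and additive on product states. It decreases under restriction to a subalgebra. If $\rho$ is a state of a tensor product and $\rho_0$ is its restriction to the first factor, then
$$D(\rho|\sigma\otimes p)=D(\rho_0|\sigma)+D(\rho|\rho_0\otimes p).$$
For factors numbered $0,\dots,m$, iteration and monotonicity give
\be\label{super} D(\rho|\sigma\otimes p^{(1)}\otimes\dots\otimes p^{(m)})\geq D(\rho_0|\sigma)+\sum_{i=1}^mD(\rho_{0i}|\rho_0\otimes p^{(i)}),\ee
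where $\rho_{0i}$ is the restriction to the factors $0$ and $i$. The factor $0$ may be $\C$.

For bounded self-adjoint $Y$,
\be\label{var} D(\rho|\sigma)\geq\rho(Y)-\log\sigma(e^Y).\ee
In particular, for $0\leq A\leq1$ and $s>0$,
\be\label{small}\rho(A)\leq s^{-1}\big(D(\rho|\sigma)+\log(1+e^s\sigma(A))\big).\ee

Let $\sigma$ be a faithful normal $\beta$-KMS state for a dynamics $\tau$ with generator $\delta$. Let $\Omega_\sigma$ be its GNS vector and $\mathcal L$ its Liouvillean. For bounded self-adjoint $P$, set $z(P)=\|e^{-\beta(\mathcal L+P)/2}\Omega_\sigma\|^2$. This vector, once normalized, defines a KMS state $\sigma^P$ for $\delta+i[P,\cdot]$, called the perturbation of $\sigma$ by $P$. For all normal $\rho$,
\be\label{pert} D(\rho|\sigma^P)=D(\rho|\sigma)+\beta\rho(P)+\log z(P),\qquad|\log z(P)|\leq\beta\|P\| .\ee
One also has
\be\label{dys-z} z(P)=\sum_{m\geq0}(-1)^m\int_{0<s_1<\dots<s_m<\beta}\sigma\big(\tau_{is_1}(P)\cdots\tau_{is_m}(P)\big)\,ds .\ee
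The integrands are defined by analytic continuation. As multilinear functions of $m$ operators, they are bounded by the product of the norms.

If $U$ is a unitary in the domain of $\delta$ and $P=-iU^*\delta(U)$, then $\sigma^P=\sigma(U\cdot U^*)$ and $z(P)=1$. So (\ref{pert}) and the invariance of $D$ give
\be\label{work} D\big(\rho(U^*\cdot U)\,|\,\sigma\big)=D(\rho|\sigma)-i\beta\,\rho(U^*\delta(U)).\ee

\section{The operators $H_x$ and the dynamics $\tau$.}

We give the references for Proposition \ref{P-dyn}.

{\it Point i).} For $\beta=\infty$, self-adjointness follows from the Kato-Rellich theorem. For $\beta<\infty$, essential self-adjointness under the integrability condition in (F) is shown in \cite{DJ}. The assertion on $\Xi_{x,t}$ follows from the Trotter formula.

{\it Point ii).} For a bounded interaction of finite range and arbitrary self-adjoint one site terms, the Lieb-Robinson bound reads
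$$\|[\tau^L_t(A),B]\|\leq C|I|\,\|A\|\,\|B\|\,e^{c|t|-{\rm dist}(y,I)},\qquad A\in\cM_I,\ B\in\cM_y,$$
with constants independent of $L$ (\cite{NSY}, Section 3). Together with the bound $2\|A\|\|B\|$, it gives (\ref{LR}). The convergence of $\tau^L$ follows from the same bound and Duhamel's formula, as in that reference.

{\it Point iii).} The existence of $\sigma_x$ at every coupling is proved in \cite{DJ}, using \cite{DJP}. It is unique because $\cM_x$ is a factor.

Suppose that the density matrix $m$ of $\mu$ is invertible. Then $\rho=\mu\otimes\gamma^{\otimes\Lambda}$ is a KMS state for the uncoupled dynamics with matter Hamiltonian $-\beta^{-1}\log m$. The state $\sigma^0_\Lambda$ is its perturbation by
$$P=\beta^{-1}\log m+\sum_{x,j}Q_{x,j}\varphi_x(ue_j).$$
For such unbounded $P$, Section 5 of \cite{DJP} gives $D(\rho|\sigma_\Lambda^0)=\beta\rho(P)+\log z(P)$. Here $\beta\rho(P)={\rm tr}\,m\log m\leq0$. Also $z(P)=z_1^{|\Lambda|}$, where $z_1=\sum_\xi\|e^{-\beta H_x/2}(\xi\otimes\Psi_0)\|^2$ is finite and $\xi$ runs over an orthonormal basis of $\C^n$. The bound for a general $\mu$ follows by lower semicontinuity.

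\end{document}
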